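# Soliton Collisions in Coupled Nonlinear Schrödinger Equations: One Elastic Collision Forces Integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two focusing nonlinear Schrödinger equations coupled by cross-phase modulation, with arbitrary dispersion and coupling coefficients. Suppose that one solution approaches a pair of solitons, one in each mode, at an integrable rate both before and after their collision. We prove that the system is then decoupled or is the Manakov system. No ansatz is made, and the amplitudes and the nonzero relative velocity are arbitrary. The result extends to any number of modes.

## 1. Introduction

A light pulse in a single-mode fibre is governed by the nonlinear Schrödinger (NLS) equation
$$iq_z+q_{tt}+2|q|^2q=0, \tag{1}$$
whose solitons collide without emitting radiation. When several modes interact, eq. (1) is replaced by coupled NLS (CNLS) equations, and one would like to know for which coefficients this property survives.

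The integrable two-mode systems were found by Zakharov and Schulman [1] from invariants of motion. Painlevé analysis gives the same list and extends it to more modes [2]. For equal dispersions, Masaki [3] has classified the two-mode cubic systems with a fourth conservation law. Porsezian [4] proposed to find the integrable cases from soliton solutions instead. He derived conditions for a Hirota bilinear form and reported, without proof, that higher soliton solutions select the known cases. None of these tests excludes an elastic collision in a non-integrable system. Such a solution need not have Hirota's form, and it might exist only at special amplitudes and speeds.

For equal dispersions, solutions that converge exponentially to two solitons in one direction of $z$ were constructed by Ianni and Le Coz [5] at high speed, and by Delebecque, Le Coz and Weishäupl [6] at any speed. The collision itself has been studied perturbatively [7] and numerically [6]. The closest rigorous results known to us concern the quartic Korteweg–de Vries equation. Martel and Merle [8] excluded pure multi-solitons in a range of speeds by comparing exponential tails, and Liu and Yang [9] excluded pure two-solitons at all speeds. The use of tails comes from [8]. Laplace transforms, combined with operators that annihilate the terms of an expansion, are used in [9].

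The aim of this paper is to turn the criterion of [4] into a theorem that needs only one collision and no ansatz. We show that an elastic collision forces an expansion of Hirota's type. This expansion forces the vanishing of a residue, as in the Painlevé test, and the residue conditions leave only the integrable cases.

## 2. Two Coupled Nonlinear Schrödinger Equations

We study the system with real coefficients
$$iu_z=c_1u_{tt}+2(\alpha|u|^2+\beta|v|^2)u,\qquad iv_z=c_2v_{tt}+2(\beta|u|^2+\gamma|v|^2)v. \tag{2}$$
For $\beta\ne0$, its known integrable cases are
$$\text{(i) } c_1=c_2,\ \alpha=\beta=\gamma;\qquad \text{(ii) } c_1=-c_2,\ \alpha=-\beta=\gamma. \tag{3}$$
The bilinear conditions of [4] are
$$c_2\alpha=c_1\beta,\qquad c_2\beta=c_1\gamma. \tag{4}$$

We assume that each mode alone carries a bright soliton, that is, $c_1\alpha>0$ and $c_2\gamma>0$. This leaves out case (ii), in which one mode is defocusing.

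Put $u_1=\sqrt{\alpha/c_1}\,u$ and $u_2=\sqrt{\gamma/c_2}\,v$, and replace $u_j$ by its conjugate if $c_j>0$. Then
$$\begin{aligned}i\partial_zu_1+d_1(\partial_t^2+2|u_1|^2+g_1|u_2|^2)u_1&=0,\\ i\partial_zu_2+d_2(\partial_t^2+2|u_2|^2+g_2|u_1|^2)u_2&=0,\end{aligned} \tag{5}$$
where $d_j=|c_j|$, $g_1=2\beta c_2/(\gamma c_1)$ and $g_2=2\beta c_1/(\alpha c_2)$. Conditions (4) become $g_1=g_2=2$. The solitons of mode $j$ are
$$R_j[a,V]=e^{i\theta_j}\,a\operatorname{sech}a(t-Vz),\qquad \theta_j=\frac{Vt}{2d_j}+\Big(d_ja^2-\frac{V^2}{4d_j}\Big)z. \tag{6}$$

We call a solution in $C(\mathbb R;H^1\times H^1)$ a *pure two-soliton* if there are amplitudes $a_j^\pm>0$ and velocities $V_1^\pm\ne V_2^\pm$ such that
$$\delta_\pm(z)=\sum_{j=1,2}\ \inf_{\vartheta,\xi\in\mathbb R}\big\|u_j(z)-e^{i\vartheta}R_j[a_j^\pm,V_j^\pm](z,\cdot-\xi)\big\|_{H^1} \tag{7}$$
tends to zero and is integrable as $z\to\pm\infty$.

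Phases and positions may drift. The outgoing velocities may differ from the incoming ones, so reflection is allowed. Any rate $|z|^{-1-\epsilon}$ suffices; for comparison, the uniqueness theorem for NLS multi-solitons in [10] assumes a high power rate. Since each $\|u_j\|_{L^2}$ is conserved, $a_j^+=a_j^-=:a_j$.

**Theorem.** *Let $d_1,d_2>0$ and $g_1,g_2\in\mathbb R$. If eq. (5) has one pure two-soliton, then either $g_1=g_2=0$, or $g_1=g_2=2$ and $d_1=d_2$. In these cases pure two-solitons exist for all amplitudes and all distinct incoming velocities.*

*In particular, for $c_1\alpha>0$ and $c_2\gamma>0$, eq. (2) has a pure two-soliton if and only if $\beta=0$ or (3)(i) holds.*

For the last statement, note that $g_1=g_2=2$ gives $\alpha\gamma=\beta^2$, hence $c_1c_2>0$. Then $d_1=d_2$ means $c_1=c_2$, and (4) gives (3)(i).

The existence part is trivial for $g_1=g_2=0$ and known for the Manakov system [11]. With $d=d_1=d_2$, $k_j=a_j+iV_j/(2d)$ and $e_j=\exp(k_jt+idk_j^2z)$, the solution is
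$$u_j=\frac{2a_je_j\,(1+r_j|e_l|^2)}{1+|e_1|^2+|e_2|^2+|r_1e_1e_2|^2},\qquad r_j=\frac{k_j-k_l}{k_j+\bar k_l},\quad l=3-j. \tag{8}$$

Sections 3–5 prove necessity. We fix a pure two-soliton. The positive constants $C$ and $\epsilon$ may change from line to line. We use scaling, translations, phase rotations, exchange of the modes, the reflection $t\to-t$, and the reversal $u_j(z,t)\to\bar u_j(-z,-t)$.

## 3. Linearized NLS Equation

We first show that the solution is exponentially close to its asymptotic solitons in all directions of the $(z,t)$ plane.

Write $S=\operatorname{sech}x$, $T=\tanh x$, $\partial=d/dx$, and
$$\begin{gathered}H=\partial^2-1,\qquad L_+=H+6S^2,\qquad L_-=H+2S^2,\\ A_+=(\partial-T)^2,\quad A_-=A_++2S^2,\qquad B_+=(\partial+T)^2,\quad B_-=B_++2S^2.\end{gathered}$$
Then $B_\pm=A_\pm^*$. Applying both sides to $e^{\nu x}$, one checks that
$$L_\pm A_\pm=A_\mp H,\qquad B_\pm A_\mp=H^2. \tag{9}$$
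These identities encode the well-known eigenfunctions of the linearized NLS equation [12].

For $\phi=p+iq$ with $p,q$ real, define the real-linear operators
$$\mathcal M\phi=L_+p+iL_-q,\qquad \mathcal A\phi=A_+p+iA_-q,\qquad \mathcal B\phi=B_-p+iB_+q.$$
Taking adjoints in (9) gives $B_\pm L_\pm=HB_\mp$. Also $A_\pm B_\mp A_\pm=A_\pm H^2=L_\mp L_\pm A_\pm$, and the right factor $A_\pm$ can be cancelled. Hence
$$\mathcal B\,i\mathcal M=iH\mathcal B,\qquad \mathcal A\mathcal B=-(i\mathcal M)^2. \tag{10}$$

Since $B_+=S\partial^2S^{-1}$ and $B_-\partial=\partial B_+$, the kernel of $\mathcal B$ is spanned by $S'$, $(xS)'$, $iS$ and $ixS$. The operator $\mathcal B:L^2\to H^{-2}$ is Fredholm, because its limits $(\partial\pm1)^2$ at $\pm\infty$ are invertible. Consequently, if
$$\int p\,xS=\int q\,(xS)'=0, \tag{11}$$
then
$$\|\phi\|_{L^2}\le C\Big(\|\mathcal B\phi\|_{H^{-2}}+\Big|\int pS\Big|+\Big|\int qS'\Big|\Big). \tag{12}$$
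Indeed, by parity and $\int xSS'\neq0$, these four integrals cannot all vanish on a nonzero element of the kernel.

**Lemma 1.** *There are solitons $u_j^\pm$ of the form (6), with constant shifts of phase and position, such that $\|u_j-u_j^\pm\|_{L^2}\le Ce^{-\epsilon|z|}$ as $z\to\pm\infty$.*

*Proof.* Consider $z\to+\infty$ and write $\delta=\delta_+$. We give the estimates for mode 1, scaled so that $a_1=1$. Those for mode 2 are the same.

For large $z$, the implicit function theorem gives $C^1$ functions $\vartheta,\xi$ such that
$$u_1=e^{i\theta_1+i\vartheta(z)}\big(S(x)+\phi(z,x)\big),\qquad x=t-V_1^+z-\xi(z),$$
where $\phi$ satisfies (11) and $\|\phi\|_{H^1}\le C\delta$. Let $n(z)$ be the sum of the $L^2$ norms of the remainders of the two modes. We have
$$\phi_z=id_1\mathcal M\phi+i(d_1g_1|u_2|^2-\vartheta')(S+\phi)+\xi'(S+\phi)_x+O(|\phi|^2).$$

Differentiating (11) gives $|\xi'|\le Cn$ and $|\vartheta'|\le C(n+\int|u_2|^2S)$. Thus the shifts $\xi$ of both modes converge, the solitons separate linearly, and $|\vartheta'|\le C(n+e^{-\epsilon z})$. With $\varrho=e^{-\epsilon z}+\delta n$, we obtain
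$$\phi_z=id_1\mathcal M\phi+iP\phi-i\vartheta'S+\xi'S'+O_{L^2}(\varrho). \tag{13}$$
Here $P$ is $d_1g_1$ times the squared modulus of the other soliton. After a reflection, that soliton lies to the right.

Put $f=(\partial+1)^{-2}\mathcal B\phi=\phi+\mathcal K\phi$, where
$$\mathcal K\phi=2(\partial+1)^{-2}\big[(T-1)\phi_x+S^2p\big].$$
Let $w=1+e^{x/2}$. The operator $(\partial+1)^{-1}$ is bounded for the norm $\|w\,\cdot\|_{L^2}$, and $|T-1|+S^2\le Cw^{-2}$. Therefore $\|w\mathcal K\phi\|_{L^2}\le C\|\phi/w\|_{L^2}$. Since $|P/w|\le Ce^{-\epsilon z}$, both $P\mathcal K\phi$ and $\mathcal K(iP\phi)$ are $O_{L^2}(e^{-\epsilon z})$.

By (10) and (13), $f_z=i(d_1H+P)f+O_{L^2}(\varrho)$. As $P$ is real, $\|f(z)\|_{L^2}\le C\int_z^\infty\varrho$. The integrals $\int pS$ and $\int qS'$ obey the same bound, by (13) and $L_-S=L_+S'=0$. Applying (12) to both modes gives
$$n(z)\le Ce^{-\epsilon z}+C\int_z^\infty\delta\,n.$$
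Take the supremum over $[z,\infty)$. Since $\int_z^\infty\delta\to0$, the last term is absorbed, and $n\le Ce^{-\epsilon z}$. Then $\vartheta$ and $\xi$ converge exponentially. ∎

Let $\mathcal E$ be the class of smooth functions for which there is an $\epsilon>0$ such that every derivative is $O(e^{-\epsilon(|z|+|t|)})$. Fix a smooth function $\chi$ equal to 0 on $(-\infty,-1]$ and to 1 on $[1,\infty)$.

**Lemma 2.** *The functions $E_j=u_j-\chi(z)u_j^+-(1-\chi(z))u_j^-$ belong to $\mathcal E$.*

*Proof.* Put $G_j=(i\partial_z+d_j\partial_t^2)E_j$. This is a polynomial in $E,\bar E$. Its coefficients have bounded derivatives of all orders, and its constant term lies in $\mathcal E$. The function $E(z)$ is bounded in $H^1$, and
$$|G|\le C\Big(|E|^3+|E|\sum_{j,\pm}|u_j^\pm|+e^{-\epsilon(|z|+|t|)}\Big).$$
By Lemma 1, $\|G(z)\|_{L^1\cap L^2}\le Ce^{-\epsilon|z|}$.

Let $m(R)=\sup_z\|E(z)\|_{L^2(t>R)}$. The set $\{E(z)\}$ is relatively compact in $L^2$, so $m(R)\to0$. On $t>R$ we have $|E|^2\le Cm(R)$. Treating small and large $|z|/R$ separately, we get $\|G(z)\|_{(L^1\cap L^2)(t>R)}\le C(m(R)^2+e^{-\epsilon R})$. Interpolation with the decay in $z$ gives
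$$\eta:=\int\|G(z)\|_{(L^1\cap L^2)(t>R)}\,dz\le C\big(m(R)^2+e^{-\epsilon R}\big)^{9/10}. \tag{14}$$

Fix a mode and a value of $z$. For $\operatorname{Im}k\ge0$ define
$$\Gamma(z',k)=e^{idk^2z'}\int_{-\infty}^Re^{-ik(t-R)}G(z',t)\,dt,$$
$$I_\pm(k)=-ie^{-idk^2z}\int_{\pm\infty}^z\Gamma\,dz',\qquad J(k)=\int_{\mathbb R}\Gamma\,dz'.$$
Duhamel's formula holds from both $z=+\infty$ and $z=-\infty$. Comparing the two versions gives $|J(k)|\le\eta$ for real $k$. Using one version for each sign of $k$ gives
$$2\pi E(z,t)=\int_{-\infty}^0e^{ik(t-R)}I_-\,dk+\int_0^\infty e^{ik(t-R)}I_+\,dk+O_{L^2}(\eta).$$

The function $J$ is holomorphic and bounded, uniformly in $R$, on a small upper half-disc about 0. The two-constants theorem therefore gives a fixed $\sigma>0$ with $|J|\le C\eta^{9/10}$ on the segment $[0,i\sigma]$.

Move both half-lines up to $\operatorname{Im}k=\sigma$. In the regions crossed, $|e^{idk^2(z'-z)}|\le1$. By Plancherel's theorem, the new half-lines contribute $e^{-\sigma(t-R)}$ times a function bounded in $L^2$. On the vertical segment $|I_+-I_-|=|J|$, so for $t\ge R$ it contributes at most $C\eta^{9/10}/(1+t-R)$. With (14), this yields
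$$m(3R/2)\le C\big(m(R)^{3/2}+e^{-\epsilon R}\big).$$
Choose $m_0>0$ small, then $R_0$ large, then $\epsilon'>0$ small. Induction gives $m(R)\le m_0e^{-\epsilon'R}$ at the points $R=(3/2)^kR_0$. The same argument applies on the left. Hence $|E|\le Ce^{-\epsilon(|z|+|t|)}$.

For the derivatives, let $w=\cosh\sigma z\,\cosh\sigma t$ with $0<\sigma<\epsilon$. Then $wE\in L^2\cap L^\infty(\mathbb R^2)$. If $wE\in H^s$, then $wG\in H^s$, because $H^s\cap L^\infty$ is an algebra. Conjugating $i\partial_z+d\partial_t^2$ by $e^{\pm\sigma z\pm\sigma t}$ gives the symbol
$$-\tau-dk^2+d\sigma^2-i\sigma(\pm1\pm2dk).$$
One plus its modulus is at least $C^{-1}(1+|\tau|+|k|)^{1/2}$. Thus $wE\in H^{s+1/2}$, and induction finishes the proof. ∎

## 4. Coupled Equations in Soliton Coordinates

Write $V_j=V_j^-$. By the symmetries we may assume $V=V_2-V_1>0$ and $a_1=1$. Put
$$b=a_2,\qquad x=t-V_1z,\qquad y=t-V_2z,\qquad u_1=e^{i\theta_1}U,\qquad u_2=e^{i\theta_2}W,$$
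and normalize so that $u_1^-=e^{i\theta_1}S(x)$. With $D=\partial_x+\partial_y$ and $\kappa_j=V/d_j$, eq. (5) becomes
$$\begin{aligned}(-i\kappa_1\partial_y+D^2-1+2|U|^2+g_1|W|^2)U&=0,\\ (i\kappa_2\partial_x+D^2-b^2+2|W|^2+g_2|U|^2)W&=0.\end{aligned}\tag{15}$$
Its linearization at $(S(x),0)$ consists of the operators
$$\mathcal L_1=-i\kappa_1\partial_y+\mathcal M,\qquad \mathcal L_2=i\kappa_2\partial_x+D^2-b^2+g_2S^2.$$
Here $\partial$ is replaced by $D$ in the operators of Section 3. The identities (10) remain valid, and all these operators commute with $\partial_y$.

We work on the half-plane $y\ge0$. A smooth function *has rate $\sigma$* if, for every $\sigma'<\sigma$, it and all its derivatives are $O(e^{-\sigma'y})$ uniformly in $x$. The next lemma adapts the analytic continuation argument behind Rellich-type theorems [13].

**Lemma 3.** *Let $j\in\{1,2\}$. If $f\in\mathcal E$ on $y\ge0$ and $\mathcal L_jf$ has rate $\sigma$, then $f$ has rate $\sigma$.*

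*Proof.* First consider
$$\mathcal L=-i\kappa\partial_y+D^2-\omega+gS^2,\qquad \kappa>0,\quad\omega,g\in\mathbb R.$$
Cut $f$ off so that it vanishes for $y\le0$, and fix $0<\sigma'<\sigma$. For some $0<\epsilon<\sigma'/2$, all derivatives of $f$ are $O(e^{-\epsilon|x|-2\epsilon y})$. Taking a geometric mean of two bounds, we may also assume that those of $\mathcal Lf$ are $O(e^{-\epsilon|x|-(\sigma'+\epsilon)y})$.

Set $\varphi=\int e^{\zeta(y-x)}f\,dy$ and $F=\int e^{\zeta(y-x)}\mathcal Lf\,dy$. For $\epsilon\le\operatorname{Re}\zeta<2\epsilon$,
$$\varphi_{xx}+(gS^2-\nu^2)\varphi=F,\qquad \nu^2=\omega-i\kappa\zeta,\quad \operatorname{Re}\nu>0. \tag{16}$$
On the wider strip $\epsilon\le\operatorname{Re}\zeta\le\sigma'$, the function $F$ is holomorphic, and $|e^{\zeta x}F|\le C(1+|\zeta|)^{-2}e^{-\epsilon|x|}$.

Let $e_\pm$ be the Jost solutions of the homogeneous equation, with $e_\pm\sim e^{\mp\nu x}$ at $\pm\infty$. On the strip, $|\operatorname{Im}\nu^2|\ge\kappa\epsilon$. Their Volterra equations therefore give $|e_\pm|\le C|e^{\mp\nu x}|$ on $\mathbb R$. Their Wronskian $w=e_+e_-'-e_+'e_-$ does not vanish, since a self-adjoint operator has no non-real eigenvalue. Also $w\sim2\nu$ for large $|\nu|$, so $1/w$ is bounded.

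Put $\Lambda=\operatorname{Re}(\nu-\zeta)$ and
$$\varphi_\pm=-\frac1w\Big(e_-\int_x^\infty e_+F+e_+\int_{\mp\infty}^xe_-F\Big).$$
These functions solve (16) and are holomorphic where $\pm\Lambda>-\epsilon$. Moreover,
$$|e^{\zeta x}\varphi_\pm|\le C(1+|\zeta|)^{-2}\quad\text{where }\pm\Lambda\ge0. \tag{17}$$
Their difference is $-w^{-1}e_+\int_{\mathbb R}e_-F$.

For fixed $\operatorname{Re}\zeta$, the number $\operatorname{Re}\nu$ increases strictly from 0 to $\infty$ with $\operatorname{Im}\zeta$. So $\{\Lambda=0\}$ is a single connected curve crossing the strip. On the arc with $\operatorname{Re}\zeta<2\epsilon$, eq. (16) and integration by parts give $\int e_-F=0$. By analyticity, this holds near the whole curve. Thus $\varphi_+$ and $\varphi_-$ join into one holomorphic function on the strip.

This function continues $\varphi$. Indeed, for $\Lambda\ne0$, no nonzero homogeneous solution stays bounded after multiplication by $e^{\zeta x}$: growth at $+\infty$ excludes $e_-$, and $|e^{\zeta x}e_+|$ is comparable to $e^{-\Lambda x}$ at both ends.

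By (17), we may invert the transform on $\operatorname{Re}\zeta=\sigma'$, which gives $|f|\le Ce^{-\sigma'y}$. All derivatives of $f$ are bounded, so interpolation shows that $f$ has rate $\sigma$.

Conjugation by $e^{i\kappa_2x/2}$ brings $\mathcal L_2$ to the form $\mathcal L$, with $\omega=b^2-\kappa_2^2/4$. For $\mathcal L_1$, eq. (10) gives
$$i(-i\kappa_1\partial_y+H)\mathcal Bf=\mathcal B(i\mathcal L_1f),\qquad \kappa_1^2\partial_y^2f=(\kappa_1\partial_y-i\mathcal M)(i\mathcal L_1f)-\mathcal A\mathcal Bf.$$
By the first identity and the case $g=0$, the function $\mathcal Bf$ has rate $\sigma$. By the second, so does $\partial_y^2f$. Integrating twice from $y=+\infty$ proves the claim. ∎

We apply this first to the velocities.

**Lemma 4.** *We have $V_j^+=V_j^-$ for $j=1,2$. Moreover, $W=W_1(x)e^{-by}+O(e^{-(b+\epsilon)y})$ on $y\ge0$, where $W_1\not\equiv0$ and*
$$W_1''+2\mu W_1'+g_2S^2W_1=0,\qquad \mu=-b+i\kappa_2/2. \tag{18}$$

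*Proof.* Using reversal and exchange of the modes, assume that $V_2^-$ is the largest of the four velocities. By Lemma 2, $U-S$ and $W$ then have some rate $\epsilon\in(0,b)$. Also $W-W^0\in\mathcal E$ on $y\ge0$, where
$$W^0=\chi(x)Q^+(y)+(1-\chi(x))Q^-(y).$$
Here $Q^\pm=e^{-i\theta_2}u_2^\pm$, except that $Q^+=0$ if $V_2^+<V_2^-$.

Suppose that $W$ has rate $\sigma\le b$. By (15), $\mathcal L_2W$ has rate $\sigma+\epsilon$, while $(\partial_y+b)W^0$ has rate $3b$. Lemma 3, applied to $(\partial_y+b)(W-W^0)$, shows that $(\partial_y+b)W$ has rate $\sigma+\epsilon$. Hence $W$ has rate $\min(\sigma+\epsilon,b)$.

After finitely many steps we reach $\sigma=b$. One more step gives the stated expansion and eq. (18). Since $W-W^0\to0$ as $|x|\to\infty$ for each $y$,
$$W_1(\pm\infty)=\lim_{y\to\infty}e^{by}Q^\pm(y).$$
In particular, $W_1(-\infty)\ne0$.

At $+\infty$, eq. (18) has a basis asymptotic to $1$ and to the growing function $e^{-2\mu x}$. No nonzero solution tends to zero there. Hence $Q^+\ne0$, that is, $V_2^+=V_2^-$.

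So one mode has the largest velocity both before and after the collision. By reflection, one mode has the smallest velocity both before and after. These modes differ, because $V_1^-\ne V_2^-$. ∎

Call a function of $x$ *regular* if it has termwise differentiable asymptotic expansions $\sum_{m\ge0}f_m^\pm e^{-m|x|}$, with constant coefficients, as $x\to\pm\infty$. The next lemma derives the expansion that the bilinear method assumes.

**Lemma 5.** *As $y\to+\infty$, uniformly in $x$ and with all derivatives,*
$$U\sim S(x)+\sum_{n\ge1}U_n(x)e^{-nby},\qquad W\sim\sum_{n\ge1}W_n(x)e^{-nby}. \tag{19}$$
*All the coefficients $U_n$ and $W_n$ are regular.*

*Proof.* Let $\mathcal X_\sigma$ consist of the functions that differ by a function of rate $\sigma$ from a finite sum $\sum_{n\ge1}f_n(x)e^{-nby}$, where each $f_n$ is bounded with all its derivatives.

By Lemmas 2 and 4, $U-S$ and $W-W^0$ lie in $\mathcal E$ on $y\ge0$. Hence they lie in $\mathcal X_\sigma$ for some $\sigma>0$. The function $W^0$ lies in every $\mathcal X_\sigma$.

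Put $\tilde\sigma=\sigma+\min(\sigma,b)$. Products of two or three elements of $\mathcal X_\sigma$ lie in $\mathcal X_{\tilde\sigma}$. By (15), so do $\mathcal L_1(U-S)$ and $\mathcal L_2(W-W^0)$. For large $N$, the operator $\Pi=\prod_{n=1}^N(\partial_y+nb)$ annihilates their finite sums. Lemma 3 then shows that $\Pi(U-S)$ and $\Pi(W-W^0)$ have rate $\tilde\sigma$.

The roots of $\Pi$ are simple, so variation of constants in $y$ gives $U-S,\ W\in\mathcal X_{\tilde\sigma}$. Iteration proves (19). By symmetry, $U$ and $W$ also have expansions in powers of $e^{-|x|}$ as $x\to\pm\infty$, uniformly in $y$.

Now fix $n,K\ge1$ and let $\Pi'=\prod_{m=0}^K(\partial_x\pm m)$. On $\pm x\ge0$, the function $\Pi'U$ and its derivatives are $O(e^{-K|x|})$. Apply $\prod_{0\le k\le nK,\ k\ne n}(\partial_y+kb)$ and use (19). This gives
$$|\Pi'U_n(x)|\,e^{-nby}\le C\big(e^{-K|x|}+e^{-nKby}\big).$$
Taking $y=|x|/(nb)$ yields $\Pi'U_n=O(e^{-(K-1)|x|})$, and likewise for its derivatives. Since $K$ is arbitrary, variation of constants shows that $U_n$ is regular. The same proof applies to $W_n$. ∎

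## 5. Reflectionless Coupled NLS Equations

The conditions on the coefficients now follow from the first two orders of (19).

**First order.** In the variable $T$, eq. (18) reads
$$(1-T^2)\,\partial_T^2W_1+2(\mu-T)\,\partial_TW_1+g_2W_1=0.$$
Its exponents at $T=\pm1$ are $0$ and $\pm\mu$. Since $\mu$ is not real and $W_1$ is regular, $W_1$ is holomorphic at both points, and hence entire in $T$. Infinity is a regular singular point, so $W_1$ is a polynomial. If its degree is $\ell\ge0$, the leading coefficient gives
$$g_2=\ell(\ell+1). \tag{20}$$
Thus each soliton must be a reflectionless potential for the other mode. The bilinear conditions (4) are the case $\ell=1$ for both modes.

Define the classical Darboux chain $\psi_0=e^{\mu x}$, $\psi_n=(\partial-nT)\psi_{n-1}$. It satisfies
$$\psi_n''+n(n+1)S^2\psi_n=\mu^2\psi_n,\qquad (\partial+nT)\psi_n=(\mu^2-n^2)\psi_{n-1}. \tag{21}$$
Then $e^{\mu x}W_1$ is a nonzero multiple of $\psi_\ell$. Put $\rho_n=|\psi_n|^2$ for real $x$. This is $e^{-2bx}$ times a polynomial in $T$, and we continue it meromorphically.

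**Second order.** The coefficient $U_1$ satisfies
$$\big[(\partial-b)^2-1+ib\kappa_1+4S^2\big]U_1+2S^2\bar U_1=0.$$
A leading term $e^{-mx}$ at $+\infty$ would require $(m+b)^2-1+ib\kappa_1=0$, which is impossible. So $U_1$ and $U_1'$ decay faster than every exponential, and Gronwall's inequality gives $U_1=0$.

Put $s_j=2b\kappa_j>0$, so that $s_1/s_2=d_2/d_1$. Write $e^{-2bx}U_2=p+iq$. The terms $e^{-2by}$ in (15) give
$$L_+p-s_1q=-C_0g_1\rho_\ell S,\qquad L_-q+s_1p=0,\qquad C_0>0. \tag{22}$$
Set
$$M=is_1,\qquad \nu^2=1+M,\qquad h=e^{\nu x}S,\qquad P_\pm=A_\pm e^{\nu x}.$$
Then $SP_+=h''$, and (9) gives $L_\pm P_\pm=MP_\mp$. Multiply the two equations (22) by $P_+$ and $-iP_-$ and add. The result is
$$\Omega'=-C_0g_1\rho_\ell h'',\qquad \Omega=P_+p'-P_+'p-i(P_-q'-P_-'q). \tag{23}$$

Let $\lambda=\nu-2b$, which is not real. By Lemma 5, $e^{-\lambda x}\Omega$ is regular. In each half-plane $\pm\operatorname{Re}x>0$, the right side of (23) is a convergent series in $e^{(\lambda\mp m)x}$ with $m$ odd and positive. Integrate this series termwise. The constant of integration must vanish, since $e^{-\lambda x}$ has no expansion in integer powers of $e^{-|x|}$.

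Hence, in both half-planes, $\Omega$ is multiplied by $-e^{i\pi\lambda}$ under $x\to x+i\pi$. The same is true of $\rho_\ell h''$ everywhere. Integrate $-C_0g_1\rho_\ell h''$ around the rectangle with vertices $\pm1$ and $\pm1+i\pi$. Each side contributes the difference of the values of $\Omega$ at its ends, so the total is zero. The only pole inside is $i\pi/2$. Therefore
$$g_1Y_\ell=0,\qquad\text{where } Y_n=\operatorname*{Res}_{x=i\pi/2}\rho_nh''. \tag{24}$$

It remains to analyse this condition for every $\ell$, amplitude and speed.

**Lemma 6.** *If $Y_\ell=0$, then either $\ell=1$ and $s_1=s_2$, or $\ell\ge2$ and $s_1<s_2$.*

*Proof.* Let $X_n$ be the residue of $\rho_nh$ at $i\pi/2$. Then $X_0\ne0$ and $Y_0=4b^2X_0\ne0$, so $\ell\ge1$.

Put $\Sigma_n=2\operatorname{Re}(\mu^2-n^2)$, so that $4|\mu^2-n^2|^2=\Sigma_n^2+s_2^2$. The first-order relations between $\psi_n$ and $\psi_{n-1}$ give $(\psi_n\bar\psi_{n-1})'=(\mu^2-n^2)\rho_{n-1}+\rho_n$, and hence
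$$\begin{aligned}(\rho_n'+2nT\rho_n)'&=\Sigma_n\rho_n+\tfrac12(\Sigma_n^2+s_2^2)\rho_{n-1},\\ (\rho_{n-1}'-2nT\rho_{n-1})'&=\Sigma_n\rho_{n-1}+2\rho_n.\end{aligned}$$
Multiply by $h$ and take residues. Derivatives have no residue, and $h''+2Th'=Mh$. We obtain
$$\begin{aligned}(n+1)Y_n&=(nM+\Sigma_n)X_n+\tfrac12(\Sigma_n^2+s_2^2)X_{n-1},\\ 2X_n&=(nM-\Sigma_n)X_{n-1}-(n-1)Y_{n-1}.\end{aligned}\tag{25}$$
In particular, $Y_1=\frac14(s_2^2-s_1^2)X_0$. This settles $\ell=1$.

For the other cases, define
$$Z_n=nM-(n-1)\frac{Y_{n-1}}{X_{n-1}},\qquad \Phi_n(Z)=\frac{\Sigma_nZ+s_2^2}{\Sigma_n-Z}.$$
The map $\Phi_n$ is an automorphism of the upper half-plane, and its only fixed point there is $is_2$. Eq. (25) becomes $2X_n=(Z_n-\Sigma_n)X_{n-1}$ and
$$(n+1)\frac{Y_n}{X_n}=ins_1-\Phi_n(Z_n),\qquad Z_{n+1}=\frac{i(2n+1)s_1+n\Phi_n(Z_n)}{n+1}, \tag{26}$$
with $Z_1=is_1$. By induction, $\operatorname{Im}Z_n>0$ and $X_n\ne0$, so all these quantities are defined.

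Suppose that $s_1\ge s_2$. Let $\Delta[r,r']$ denote the closed disc with diameter $[ir,ir']$. The disc $\Delta_n=\Delta[s_2^2/(ns_1),\,ns_1]$ has hyperbolic centre $is_2$, so $\Phi_n$ preserves it and its boundary. Moreover,
$$\Delta[s_1,ns_1]\subset\Delta_n\subset\Delta[0,ns_1].$$
If $Z_n\in\Delta[s_1,ns_1]$, then $\Phi_n(Z_n)\in\Delta[0,ns_1]$, and (26) gives $Z_{n+1}\in\Delta[s_1,(n+1)s_1]$. Hence $Z_n\in\Delta[s_1,ns_1]$ for all $n$.

Now let $\ell\ge2$ and $Y_\ell=0$. Then $\Phi_\ell(Z_\ell)=i\ell s_1$ lies on the boundary of $\Delta_\ell$, and so does $Z_\ell$. The smaller disc $\Delta[s_1,\ell s_1]$ meets that boundary only at $i\ell s_1$. Thus $i\ell s_1$ is a fixed point of $\Phi_\ell$. This means $\ell s_1=s_2$, which contradicts $s_1\ge s_2$. ∎

**Proof of the Theorem.** By (20), (24) and Lemma 6, $g_1\ne0$ implies
$$(g_2=2\ \text{and}\ d_2=d_1)\qquad\text{or}\qquad(g_2\ge6\ \text{and}\ d_2<d_1).$$
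The same implication holds with the modes exchanged. So if one coupling is nonzero, both are, and then $d_2\le d_1\le d_2$. This leaves only $d_1=d_2$ and $g_1=g_2=2$. ∎

## 6. Three and More Coupled NLS Equations

Consider
$$i\partial_zq_j=c_j\partial_t^2q_j+2\sum_{k=1}^N\alpha_{jk}|q_k|^2q_j,\qquad \alpha_{jk}=\alpha_{kj}\in\mathbb R,\quad c_j\alpha_{jj}>0. \tag{27}$$
For $N=3$, this is the focusing case of the three-mode system in [4]. The mass of each mode is conserved, so a mode that is empty at $z=-\infty$ stays empty. The Theorem therefore applies to each pair of modes.

**Corollary.** *Modes $j\ne k$ of eq. (27) support a pure two-soliton if and only if $\alpha_{jk}=0$, or $c_j=c_k$ and $\alpha_{jj}=\alpha_{jk}=\alpha_{kk}$. If all couplings are nonzero, one pure two-soliton for each pair forces eq. (27) to be the $N$-component Manakov system.*

We have thus shown that a single elastic collision decides the integrability of the focusing two-mode equations. Outside the integrable cases there are no exceptional amplitudes or speeds. In particular, the bilinear conditions (4) with $c_1\ne c_2$ admit no pure two-soliton, of Hirota's form or otherwise, and the one-dimensional solutions of [5, 6] are never pure for a coupled system other than Manakov's. The proof gives no lower bound on the emitted radiation. It also does not cover convergence at a non-integrable rate, or solitons that occupy both modes at once.
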